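# The Bohigas–Giannoni–Schmit conjecture for complete and dense quantum graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Laplacian with standard vertex conditions on the complete metric graph with $n$ vertices. The edge lengths are arbitrary rationally independent numbers, bounded by a constant times their mean. We prove that as $n\to\infty$ all local spectral statistics converge to those of the Gaussian Orthogonal Ensemble, as predicted by Kottos and Smilansky in 1997. The same holds for all sufficiently dense regular expanders. With a magnetic field that breaks time reversal, the limit is the Gaussian Unitary Ensemble. The graph, the lengths and the vertex conditions are all deterministic. As a consequence, the periodic-orbit sum in the trace formula reproduces the random-matrix form factor, both before and after the Heisenberg time.

## 1. Introduction

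The trace formula for metric graphs goes back to Roth and was developed by Kottos and Smilansky [KS] and by Kostrykin, Potthoff and Schrader [KPS]. It expresses the spectrum exactly as a sum over periodic orbits. This made graphs a principal test case for the conjecture of Bohigas, Giannoni and Schmit [BGS] that chaotic quantum systems have random-matrix spectral statistics. Kottos and Smilansky observed these statistics numerically on complete graphs with incommensurate lengths. Tanner [T] conjectured them for general well-connected graphs.

**Previous results.**

- Berkolaiko, Schanz and Whitney [BSW] obtained the first off-diagonal terms of the form factor by summing selected families of orbit pairs.
- Gnutzmann and Altland [GA] and Pluhař and Weidenmüller [PW] derived universality by supersymmetric saddle-point methods, at a physical level of rigour.
- Star graphs do not have random-matrix statistics [BK].
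- The strongest rigorous result I know is due to Maltsev and Osman [MO]. They obtain the GOE/GUE variance of mesoscopic linear statistics when the graph or the vertex scattering matrices are random. Their windows contain polynomially many eigenvalues, and they record the conjecture for deterministic graphs as open.

Bulk universality is known for Lévy matrices in certain regimes [ALY] and for adjacency matrices of random regular graphs [BHKY, BH, HHW]. These theorems do not apply here. Our secular matrix has Cauchy tails, its diagonal depends on its other entries, and it is nonlinear in the spectral parameter.

**Setting.** Take a simple $d$-regular graph on $n$ vertices, with adjacency matrix $A$, edge lengths $\ell_e>0$ and total length $L$. Each edge $uv$ carries a unimodular magnetic phase $\omega_{uv}=\overline{\omega_{vu}}$.

The Laplacian is defined by the form $\sum_e\int_0^{\ell_e}|f_e'|^2$. Its domain consists of edgewise $H^1$ functions admitting vertex values with $f_e(0)=f(u)$ and $f_e(\ell_e)=\omega_{uv}f(v)$ for $e=uv$. When $\omega\equiv1$ this gives the standard (Kirchhoff) conditions. In general it gives their magnetic perturbations, as in [KPS]. Write the eigenvalues as $k_j^2$, with $0\le k_1\le k_2\le\cdots$.

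Let $\mathrm{Sine}_\beta$ be the bulk limit of the GOE ($\beta=1$) or GUE ($\beta=2$), with unit intensity and correlation functions $\varrho^{\beta}_r$.

**Theorem 1.** *For every $a>0$ there is $\varepsilon>0$ with the following property. Consider any sequence of such graphs, with $n\to\infty$, satisfying:*

1. *$d\ge n^{1-\varepsilon}$ and $\|A/d-\mathbf 1\mathbf 1^{T}/n\|\le n^{-a}$.*
2. *The lengths are rationally independent, and $\ell_e\le C_0L/(nd)$ for a fixed $C_0$.*
3. *Either $\omega\equiv1$ (put $\beta=1$), or $\|(\omega_{uv}^2A_{uv})_{u,v}\|\le dn^{-a}$ (put $\beta=2$).*

*Let $k$ be uniform on $[0,K]$. As $K\to\infty$ and then $n\to\infty$, the point process $\{L(k_j-k)/\pi\}_j$ converges in law to $\mathrm{Sine}_\beta$. Moreover, for every $r$ and $\varphi\in C_c(\mathbb R^r)$,*
$$\lim_{n\to\infty}\lim_{K\to\infty}\frac1K\int_0^K\sum_{j_1,\dots,j_r\ \mathrm{distinct}}\varphi\Big(\tfrac L\pi(k_{j_1}-k),\dots,\tfrac L\pi(k_{j_r}-k)\Big)dk=\int\varphi\,\varrho_r^\beta .$$
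*In the same limit, the empirical distribution of the spacings $L(k_{j+1}-k_j)/\pi$, $k_j\le K$, converges to the Gaudin–Mehta distribution.*

Complete graphs and Paley graphs satisfy hypothesis 1. Independent uniform phases satisfy the second alternative of hypothesis 3 with high probability if $a<1/3$. The theorem does not cover graphs of bounded degree.

Let $W(\mathfrak c)$ be the product of the vertex scattering amplitudes along a periodic orbit $\mathfrak c$, and put
$$\mathcal A(\ell)=\sum_{\mathfrak c\ \mathrm{primitive},\ p\ge1,\ p|\mathfrak c|=\ell}|\mathfrak c|\,W(\mathfrak c)^p\in\mathbb R .$$

**Corollary 2.** *Under the same hypotheses, vaguely on $(0,\infty)$,*
$$\sum_\ell\Big(\frac{\mathcal A(\ell)}{2L}\Big)^2\delta_{\ell/2L}\longrightarrow K_\beta(t)\,dt .$$
*Here $K_2(t)=\min(t,1)$, while $K_1(t)=2t-t\log(1+2t)$ for $t\le1$ and $K_1(t)=2-t\log\frac{2t+1}{2t-1}$ for $t\ge1$.*

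**Method.** Section 2 reduces the problem to a random $n\times n$ matrix $H$, and Section 3 proves that its eigenvectors are delocalized. Section 4 contains the central observation: forcing one or two random edges to carry a prescribed small weight hardly changes the law of $H$. This makes the local statistics stationary under Dyson Brownian motion. Sections 5 and 6 show that the spectrum of the graph locally coincides with that of $nH$.

Besides textbook facts, the proof of Theorem 1 uses one external result.

**Theorem A** (Landon–Sosoe–Yau [LSY, Theorem 2.2 and the remark following it, at energy $0$]). *Fix $\delta,\sigma>0$. Let $n^{-1+\delta}\le g\le n^{-\delta}$, $g'\le n^{-\delta}$ and $gn^\sigma\le t\le n^{-\sigma}g'^2$. Let $V$ be a deterministic real diagonal matrix with $\|V\|\le n^{C}$. Suppose $m_V(z)=n^{-1}\operatorname{Tr}(V-z)^{-1}$ satisfies $c\le\operatorname{Im}m_V(E+i\eta)\le C$ for $|E|\le g'$ and $g\le\eta\le10$.*

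*Let $m_t$ solve $m_t(z)=m_V(z+tm_t(z))$ with $\operatorname{Im}m_t>0$, and put $\rho_t=\pi^{-1}\operatorname{Im}m_t(i0)$. If $W$ is GOE or GUE with off-diagonal variance $1/n$, then all correlation functions of the spectrum of $n\rho_t(V+\sqrt tW)$ converge vaguely to those of $\mathrm{Sine}_\beta$.*

Several ideas are borrowed:

- the torus average of Barra and Gaspard [BG], and Lloyd's averaging identity [Ll];
- the moment argument of Combes, Germinet and Klein [CGK], and Chatterjee's concentration method [Ch];
- delocalization through resonances and fractional moments [AW, BoG];
- the comparison of local moves with Dyson Brownian motion [BHKY];
- the use of two resolvents to control eigenvector overlaps [CES].

**Conventions.** Put $\kappa=\min(a,1/6)$ and take $\varepsilon$ to be a small absolute multiple of $\kappa$. Constants $C$ in exponents $n^{C\varepsilon}$ are absolute.

An event holds *w.o.p.* if it fails with probability $O(n^{-D})$ for every $D$. We write $\xi\prec\delta$ if $|\xi|\le n^{c}\delta$ w.o.p. for every $c>0$. If $|\xi|$ and $1/\delta$ are polynomially bounded, this relation passes to conditional expectations of $\xi$, by Markov's inequality.

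We write $E_{uv}$ for the matrix units, $\|\cdot\|_{\max}$ for the largest modulus of an entry, and $\|\cdot\|_1$ for the trace norm.

## 2. Reduction to a random matrix

For $e=uv$ let $\Pi_e=E_{uu}+E_{vv}$ and
$$H_e(\theta_e)=\frac1d\Big(\cot\theta_e\,\Pi_e-\csc\theta_e\,(\omega_{uv}E_{uv}+\omega_{vu}E_{vu})\Big),\qquad H(\theta)=\sum_eH_e(\theta_e).$$
On the range of $\Pi_e$, the matrix $H_e$ has fixed eigenvectors and eigenvalues
$$d^{-1}\cot(\theta_e/2),\qquad -d^{-1}\tan(\theta_e/2).\tag{2.1}$$
So $H_e$ decreases between its poles $\theta_e\in\pi\mathbb Z$, and at each pole exactly one eigenvalue jumps. Put $h_e=1/(d|\sin\theta_e|)$, so that $\|H_e\|\le2h_e$.

Let $n_-$ count nonpositive eigenvalues. Off the poles, define
$$N(\theta)=\sum_e\lfloor\theta_e/\pi\rfloor+n_-(H(\theta)).$$
Then $N(k\ell)=\#\{j:k_j\le k\}$ for $k>0$. To see this, split the form domain into functions vanishing at the vertices and edgewise solutions of $-f''=k^2f$. The two parts are orthogonal for the form $\int|f'|^2-k^2|f|^2$, which equals $kd\langle f,H(k\ell)f\rangle$ on the second part.

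By (2.1) and rank-one interlacing, $N$ is nondecreasing in each coordinate. Also, $N(\theta)-\sum_e\theta_e/\pi$ is bounded and $2\pi$-periodic.

Put $w_e=\ell_e/L$, so that $\sum w_e=1$ and $w_e\le C_0/(nd)$, and set
$$\mathcal N(s,t]=N(\theta+tw)-N(\theta+sw).$$
At $\theta=k\ell$ this counts the points $L(k_j-k)$ in $(s,t]$. As a function on the torus it is bounded and continuous almost everywhere. By Weyl's equidistribution theorem, the joint law of finitely many such counts converges, as $K\to\infty$, to their law under uniform $\theta$.

**From now on the $\theta_e$ are independent and uniform modulo $2\pi$.**

**Lemma 3.** *$\mathbb E\mathcal N(s,t]=(t-s)/\pi$, and every moment of $\mathcal N(s,t]$ is bounded uniformly in $n$.*

*Proof.* Move from $\theta+sw$ to $\theta+tw$ one coordinate at a time. This writes $\mathcal N=\sum_e\mathcal N_e$ with $\mathcal N_e\ge0$. By periodicity, the average of $\mathcal N_e$ over $\theta_e$ alone is $(t-s)w_e/\pi$. Changing $\theta_e$ changes $\mathcal N$ by at most $2$. Hence
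$$\mathbb E\mathcal N^{p+1}\le\sum_e\mathbb E\big[\mathcal N_e(\inf\nolimits_{\theta_e}\mathcal N+2)^p\big]\le\frac{t-s}\pi\,\mathbb E(\mathcal N+2)^p,$$
and induction on $p$ finishes the proof. ∎

## 3. Local law and delocalization

Let $z=E+i\eta$, $G=(H-z)^{-1}$, $m=n^{-1}\operatorname{Tr}G$ and $m_*=-1/(z+i)$.

To *open* an edge means to replace $H_e$ by $-i\Pi_e/d$. Let $G^S$ be the resolvent with the edges of $S$ opened, and let $\mathbb E_S$ average over their phases.

By (2.1), $H_e$ is holomorphic in $q=e^{i\theta_e}$ on the unit disc. It has nonpositive imaginary part there and equals $-i\Pi_e/d$ at $q=0$. The mean value property and the resolvent identity give
$$\mathbb E_SG=G^S,\qquad \operatorname{Im}G^S\ge\eta\,G^S(G^S)^*,\qquad \operatorname{Im}G^S\ge\eta\,(G^S)^*G^S.\tag{3.1}$$
In particular $\mathbb Em=m_*$, so the mean eigenvalue density of $nH$ is
$$\frac1{\pi(1+x^2/n^2)}.\tag{3.2}$$
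When $S$ is the set of edges at $u$, we write $G^u$, $\mathbb E_u$ and $\mathbb P_u$. In that case $u$ decouples, and $G^u_{uu}=m_*$.

We also use the elementary inequality
$$\frac1{|\lambda-z|}\le1+5\sum_{j\ge0:\ 2^j\eta\le1}\operatorname{Im}\frac1{\lambda-E-i2^j\eta},\qquad\lambda\in\mathbb R.\tag{3.3}$$

**Proposition 4.** *Uniformly for $|E|\le1$ and $n^{-1+2\varepsilon}\le\eta\le1$,*
$$\|G\|_{\max}\prec1,\qquad |m-m_*|\prec(d\eta)^{-1/3}.$$

*Proof.* We lower $\eta$ in finitely many rounds, each by a factor $n^{\varepsilon/200}$. The bound $|G_{uu}|\prec1$ is trivial for $\eta\ge1$. Suppose it holds on the range already covered.

Since $\eta\operatorname{Im}G_{uu}$ increases with $\eta$, the spectral theorem and (3.3) give, throughout the enlarged range,
$$\|G\|_{\max}\prec n^{\varepsilon/200}\le\Lambda^{1/2},\qquad\text{where }\Lambda:=(d\eta)^{1/100}.\tag{3.4}$$
From (3.4) we will deduce the bound on $m$ and $|G_{uu}|\prec1$. The off-diagonal bound then follows from (3.3).

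**Step 1: stability.** Open the edges at $u$ one at a time. By (3.1), all intermediate resolvents have entries $\prec\Lambda$. Opening $e$ changes the resolvent by a matrix of rank at most two, so by at most $4/\eta$ in trace norm. By the resolvent identity and (3.1), this change is also $\prec h_e\Lambda/\eta$.

The sum $\sum_{e\ni u}\min(1,h_e)$ has independent terms in $[0,1]$ and mean $O(\log d)$, so it is $\prec1$. Therefore
$$d^{-1}\|G-G^u\|_1\prec\Lambda^{-99}.\tag{3.5}$$

**Step 2: concentration.** Let $Z$ be an average of variables $\xi_u$ indexed by vertices, and let $Z^u$ be independent of the phases at $u$. Assume all these variables are polynomially bounded, and let $n^{-C}\le\delta\le M$. Then
$$|\xi_u|\prec M,\quad(\mathbb E_u\xi_u)_+\prec\delta,\quad|Z-Z^u|\prec\delta\quad\Longrightarrow\quad Z_+\prec\sqrt{M\delta}.\tag{3.6}$$
Indeed, replacing $Z_+^p$ by $(Z^u)_+^p$ gives
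$$\mathbb EZ_+^{p+1}=\operatorname{avg}_u\mathbb E[\xi_uZ_+^p]\le n^{o(1)}M\delta\,\mathbb E(Z_++\delta)^{p-1}.$$
Hölder's and Markov's inequalities now prove (3.6).

Apply (3.6) to plus and minus the real and imaginary parts of $G_{uu}-m_*$, computing $Z^u$ from $G^u$. For any fixed vertex set $U$ with $|U|\ge d$ we obtain
$$\big|\operatorname{avg}_{v\in U}G_{vv}-m_*\big|\prec\Lambda^{-49}.\tag{3.7}$$
This proves the bound on $m$.

Define
$$y_v=\min\big(1,\sqrt{\operatorname{Im}G_{vv}}\big),\qquad Y_u=\operatorname{avg}_{v\sim u}y_v.$$
Since $\operatorname{Im}m_*\ge2/5$, the bounds (3.3), (3.4) and (3.7) imply that w.o.p.
$$Y_u\ge2/\Lambda,\qquad\operatorname{avg}_{v\sim u}|G_{vv}|\le C\log n.\tag{3.8}$$

**Step 3: the contribution of one edge.** Fix $u$, and put $\Sigma=-1/G_{uu}$ and $\tau=\Lambda^{-25}$. For $v\sim u$ let $x_v=d\tan\theta_{uv}$. On $[-d,d]$ the density of $x_v$ lies between $1/(2\pi d)$ and $1/(\pi d)$.

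Let $P$ be a set of at most $\Lambda$ neighbours of $u$, and put
$$V=\sum_{v\in P}H_{uv},\qquad\hat G=(H-V-z)^{-1}.$$
Here $H_{uv}$ denotes the matrix $H_e$ of the edge $e=uv$. Thus $\hat G$ is independent of the phases of these edges. Call $v\in P$ *isolated* if $|\hat G_{vx}|,|\hat G_{xv}|\le\tau$ for all $x\in(P\cup\{u\})\setminus\{v\}$. We need two facts.

**(a)** Given all other phases, with probability at least $1/2$ either $\|G\|_{\max}>\Lambda$ or $\|G-\hat G\|_{\max}\le\tau/2$.

Indeed, with probability $1-O(\Lambda d^{-1/2})$ all the deleted edges have $h_e\le d^{-1/2}\le\Lambda^{-50}$. On that event the Neumann series gives (a).

**(b)** Suppose $\|G\|_{\max}\le\Lambda$, $|\Sigma|\le100$, and $|x_{v'}|\ge1$ for all $v'\in P$. If $v$ is isolated, then
$$\operatorname{Im}\Sigma\ge\frac{\operatorname{Im}\hat G_{vv}}{4|x_v+\hat G_{vv}|^2}-C\Lambda^{-21}.\tag{3.9}$$

To prove this, let $\psi=Ge_u/G_{uu}$ and $\xi=-\Sigma e_u-V\psi$. Then $\psi=\hat G\xi$, the vector $\xi$ is supported on $P\cup\{u\}$, and $\sum_x|\xi_x|\le C\Lambda^2$. Isolation gives $\psi_v=\hat G_{vv}\xi_v+O(\tau\Lambda^2)$.

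Since $\psi_u=1$, the definition of $\xi$ gives $|x_v\xi_v+\psi_v|=1/|\cos\theta_{uv}|\ge1$. Hence $|\xi_v|\,|x_v+\hat G_{vv}|\ge1/2$. Finally, $\operatorname{Im}\hat G\ge0$ and isolation imply
$$\operatorname{Im}\Sigma=\eta\|\psi\|^2=\langle\xi,(\operatorname{Im}\hat G)\xi\rangle\ge|\xi_v|^2\operatorname{Im}\hat G_{vv}-C\tau\Lambda^4 .$$
This proves (3.9).

**Step 4: $Y_u$ is bounded below by a constant.** Let $c_0\le1/8$ be a small absolute constant. Put $\gamma_v=G^u_{vv}$, define $y'_v$ and $Y'_u$ using $G^u$ in place of $G$, and let $Y=\min(Y'_u,c_0)$. We claim that w.o.p.
$$\mathbb E_uy_u\ge4Y.\tag{3.10}$$

Condition on the phases away from $u$. By (3.1) and (3.4)–(3.8), w.o.p. we have $Y\ge1/\Lambda$, $|\gamma_v|\le\Lambda$, $\operatorname{avg}_{v\sim u}\operatorname{Im}\gamma_v\le2$, and
$$\mathbb P_u(\|G\|_{\max}>\Lambda)\le n^{-1},\qquad\mathbb E_u\operatorname{avg}_{v\sim u}\big(|G_{uv}|+|G_{vu}|+|G_{vv}-\gamma_v|\big)\le\Lambda^{-49}.\tag{3.11}$$
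The neighbours with $y'_v\ge Y/2$ and $\operatorname{Im}\gamma_v\le Y^{-2}$ satisfy $\sum y'_v\ge d(Y-Y/2-2Y^2)\ge dY/4$. Choose a set $S$ of at most $\lceil d/2\rceil$ of them with $\sum_Sy'_v\ge dY/8$.

Call $v\in S$ *resonant* if
$$|x_v|\ge1\quad\text{and}\quad|x_v+\operatorname{Re}\gamma_v|\le by'_v/Y,$$
where $b\ge4$ is an absolute constant. These events are independent. Each has probability at most $b\Lambda/d$, and their probabilities sum to at least $b/(16\pi)$. Fix $b$ so that some vertex is resonant with probability at least $0.99$.

Apply Step 3 with $P=\{v\}$. Call $v$ *faulty* if it is not isolated or if $|\hat G_{vv}-\gamma_v|>\tau$. This event is independent of $x_v$. By (a), (3.11) and Markov's inequality,
$$\mathbb P_u(\text{some resonant vertex is faulty})\le C\Lambda\cdot\tau^{-1}\Lambda^{-49}=C\Lambda^{-23}.$$
A resonant, non-faulty $v$ satisfies
$$\operatorname{Im}\hat G_{vv}\ge\tfrac12\operatorname{Im}\gamma_v,\qquad|x_v+\hat G_{vv}|\le(b+2)\sqrt{\operatorname{Im}\gamma_v}\,/Y.$$
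If also $|\Sigma|\le100$ and $\|G\|_{\max}\le\Lambda$, then (3.9) yields $\operatorname{Im}\Sigma\ge c_1Y^2$, with $c_1>0$ depending only on $b$.

For $s\in[Y,1]$ let
$$p_s=\operatorname{Im}\frac{-1}{\Sigma+is}\le\min(1/s,1/|\Sigma|).$$
As in (3.1), averaging $p_s$ over some edges opens them. Opening $j$ edges at $u$ makes $\operatorname{Im}\Sigma\ge j/d$, and opening all of them makes $\Sigma=z+i$. In particular $\mathbb E_up_s\ge0.3$. The exceptional events contribute to this expectation as follows.

- The event that no vertex is resonant contributes at most $0.03$. Indeed, it does not involve the edges to neighbours outside $S$. There are at least $d/3$ of these, so averaging over them bounds $p_s$ by $3$.
- The event $|\Sigma|>100$ contributes at most $0.01$.
- The event that some resonant vertex is faulty, or that $\|G\|_{\max}>\Lambda$, contributes $o(1)$, because $p_s\le\Lambda$.

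Consequently
$$\mathbb E_u\big[p_s;\ \operatorname{Im}\Sigma\ge c_1Y^2\big]\ge1/4.\tag{3.12}$$

Write $I=\operatorname{Im}\Sigma$. From $p_s\le(I+s)/(|\Sigma|^2+s^2)$ and $I\le|\Sigma|$ we get
$$Y\int_Y^1p_s\frac{ds}s\le\min\Big(1,\ C\,\frac{Y+\sqrt{YI}}{|\Sigma|}\Big).$$
When $I\ge c_1Y^2$, the right side is at most $C'\min(1,\sqrt I/|\Sigma|)=C'y_u$. Integrating (3.12) gives $\mathbb E_uy_u\ge cY\log(1/Y)$, with $c$ independent of $c_0$. This proves (3.10) when $c_0$ is small.

Now apply (3.6) to $\xi_u=4\min(Y_u,c_0)-y_u$, averaged over the neighbours $u$ of a vertex $x$. By (3.5), replacing $G$ by $G^u$ changes every neighbourhood average of $y$ by $\prec\Lambda^{-49}$. So w.o.p., for every $x$,
$$Y_x\ge4\min\big(\min\nolimits_uY_u,\ c_0\big)-\Lambda^{-24}.$$
Take the minimum over $x$ and use (3.8). This forces $\min_uY_u\ge c_0$.

**Step 5: the pointwise bound.** Let $r=\lceil\log^2n\rceil$. By Step 4 and (3.8), w.o.p. at least $c_0d/3$ neighbours $v$ of $u$ are *good*, meaning $\operatorname{Im}G_{vv}\ge c_0^2/4$ and $|G_{vv}|\le r$. Call $v,x$ *close* if $|G_{vx}|+|G_{xv}|>\tau/2$. By (3.1), w.o.p. each vertex is close to at most $Cd\Lambda^{-49}$ others.

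Sample a list $P$ of $r$ distinct neighbours of $u$ uniformly, independently of $\theta$. It contains at least $c_0r/6$ good vertices w.o.p. The probability that more than $\log n$ of its entries are close to $u$ or to an earlier entry is at most $(Cr^2\Lambda^{-49})^{\log n}$. The same holds with the list reversed.

So w.o.p. some good entry is close neither to $u$ nor to another entry. By (a), it follows that w.o.p.
$$P\text{ contains an isolated }v\text{ with }\operatorname{Im}\hat G_{vv}\ge c_0^2/8\text{ and }|\hat G_{vv}|\le2r.\tag{3.13}$$

Call $v\sim u$ *strong* if $1\le|x_v|\le r^4$. The event (3.13) depends only on $(P,\hat G)$. Conditioning all members of $P$ to be strong does not change the law of this pair. Let $\mathcal B=\{\|G\|_{\max}\le\Lambda,\ |G_{uu}|>r^9\}$. Since $|G_{uu}|\le1/\operatorname{Im}\Sigma$, the bound (3.9) shows that
$$\mathbb P(\mathcal B\mid\text{all of }P\text{ is strong})=O(n^{-D})\quad\text{for every }D.$$
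This conditional probability equals $\mathbb E[1_{\mathcal B}\binom\nu r]/\mathbb E\binom\nu r$, where $\nu$ is the number of strong neighbours.

The variable $\nu$ is binomial with mean $\mu\asymp r^4$. By Chernoff's bound, $\nu-r\ge(1-1/r)\mu$ w.o.p. On that event $\binom\nu r\ge\frac14\mathbb E\binom\nu r$. Hence $\mathcal B$ fails w.o.p., so $|G_{uu}|\prec1$. This completes the round. ∎

## 4. Stationarity under Dyson Brownian motion

Put $X=nH$, $R(\zeta)=(X-\zeta)^{-1}$ and $\langle X\rangle=(1+X^2)^{1/2}$. Note that $\operatorname{Tr}R(\zeta)=m(\zeta/n)$.

Let $W_s$ be an independent real symmetric ($\beta=1$) or Hermitian ($\beta=2$) Brownian motion with generator
$$\mathcal LF=\tfrac12\sum_{u,v}\big(F''[E_{uv},E_{vu}]+1_{\beta=1}F''[E_{uv},E_{uv}]\big).$$
Derivatives of functions of a Hermitian matrix are extended complex-multilinearly. Set $T=n^{3\varepsilon}$.

**Lemma 5.** *Uniformly for $0\le s\le T$, we have $n\max_u(\langle X+W_s\rangle^{-1})_{uu}\prec n^{5\varepsilon}$.*

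*Proof.* Fix $\eta\in[n^{-1+5\varepsilon},1]$ and let $G=(H+W_s/n-i\eta)^{-1}$. Itô's formula gives
$$dG=-n^{-1}G\,dW\,G+n^{-2}\big((\operatorname{Tr}G)G^2+1_{\beta=1}G^3\big)ds.$$
Stop when $\|G\|_{\max}$ reaches $n^{\varepsilon/2}$. By $\operatorname{Im}G=\eta GG^*$, up to time $T$ each entry has total drift $O(n^{-\varepsilon})$ and quadratic variation $O(n^{-6\varepsilon})$. So w.o.p. the entries move by $o(1)$, and they remain $\prec1$ by Proposition 4. Now use (3.3) and $|\lambda-i/n|^{-1}\le n^{5\varepsilon}|\lambda-in^{-1+5\varepsilon}|^{-1}$. ∎

Let $\rho=\log^2n$, and call $e$ *active* if $1/\rho\le h_e\le\rho$. Define
$$B_e=-nw_eH_e'(\theta_e)\ge0,\qquad B=\sum_{e\ \mathrm{active}}B_e,\qquad B^\circ=B-1.$$
Thus $-B$ is the velocity of $X$ when the active phases move in the direction $w$. We have $\|B_e\|\le Ch_e^2$, and each vertex meets $\prec1$ active edges. Hence $\|B\|\prec1$.

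We use two kinds of test functions of $X$. In their derivatives, $W_s$ and $B$ are held fixed.

- **(I)** $F=\exp\big(i\operatorname{Tr}\varphi(X+W_s)\big)$, with a fixed real $\varphi\in C_c^\infty(\mathbb R)$ and $s\le T$.
- **(II)** $F=\Psi(\zeta):=\operatorname{Tr}\big(\operatorname{Im}R(\zeta)\,B^\circ\operatorname{Im}R(\zeta)\,B^\circ\big)$, with $\operatorname{Im}\zeta\ge1$ and $|\zeta|\le2n^{4\varepsilon}$.

**Proposition 6.** *For these functions, $|\mathbb E\mathcal LF|+|\mathbb EF'[\mathrm{Id}]|\le n^{-\kappa+C\varepsilon}$.*

*Proof.* Put $h=d^{-1/6}$ and $M=n^{C\varepsilon}$.

**Derivative bounds.** In this part $X$ stands for $X+W_s$ in case (I). Let $V$ be Hermitian, supported on at most four vertices, with entries bounded by $10h$. By Lemma 5, w.o.p. $\|\langle X\rangle^{-1/2}nV\langle X\rangle^{-1/2}\|\le1/2$ for all such $V$. Then
$$\big\|\langle X\rangle^{1/2}(X+nV-\zeta)^{-1}\langle X\rangle^{1/2}\big\|\le C(1+|\zeta|)^2(1+|\operatorname{Im}\zeta|^{-1}).\tag{4.1}$$
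At $\zeta=i$ this follows from a Neumann series. For other $\zeta$, apply the resolvent identity twice.

Differentiate a trace of resolvents and factors $B^\circ$ in the directions $nE_{uv}$. The result is a sum of products of entries $n(R\cdots R)_{xy}$, each chain beginning and ending with a resolvent. Such an entry equals $\langle\alpha_x,Q\alpha_y\rangle$, where $\alpha_x=\sqrt n\langle X\rangle^{-1/2}e_x$ has $\|\alpha_x\|^2\prec n^{5\varepsilon}$, and $\|Q\|$ is controlled by (4.1) and $\|B^\circ\|$. In case (I), we reduce to resolvents by the Helffer–Sjöstrand formula, with an extension satisfying $|\bar\partial\tilde\varphi|\le C|\operatorname{Im}\zeta|^{10}$.

It follows that w.o.p. $F$ and its first three derivatives in the directions $nE_{uv}$ are bounded by $M$ at all the points $X+nV$. They are always polynomially bounded.

Introduce the kernels
$$J_{uv}=n^2F''[E_{uu},E_{vv}],\qquad J'_{uv}=n^2F''[E_{uv},E_{vu}],\qquad J''_{uv}=n^2F''[E_{uv},E_{uv}].$$
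W.o.p. each has the form $\langle p_u,q_v\rangle$ for Hilbert space vectors with $\|p_u\|,\|q_v\|\le\sqrt M$. Indeed, the entries above have this form, and it is preserved by products, sums and integrals. For such a kernel and any matrix $D$,
$$\Big|\frac1n\sum_{u,v}D_{uv}\langle p_u,q_v\rangle\Big|\le M\|D\|.$$

By hypothesis 1, an average of any of these kernels over adjacent pairs, or over endpoints of two-step walks, equals its average over all pairs up to $Mn^{-a}$. With hypothesis 3 this gives
$$\operatorname{avg}_{u\sim v}\big(J'_{uv}+\omega_{uv}^2J''_{uv}\big)=2\mathcal LF+O(Mn^{-a}).\tag{4.2}$$

**Insertion.** Independently of $\theta$, choose a random pattern of one of three types:

1. one uniform edge $e_1$;
2. two distinct uniform edges $e_1,e_2$;
3. two distinct uniform edges $e_1,e_2$ at a uniform vertex.

Fix signs $\sigma_i=\pm1$, and condition on $\sigma_id^{-1}\cot\theta_{e_i}\in[h,2h]$ for each edge of the pattern. Each condition has probability $p\asymp1/(dh)$.

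The conditioned law of $\theta$ has a density $Z$, the average over patterns of the normalized indicators of these conditions. Two independent patterns share an edge with probability $O(1/(nd))$, and share two edges with probability $O(1/(nd^2))$. Hence
$$\operatorname{Var}Z\le\frac C{ndp}+\frac C{nd^2p^2}\le\frac{Ch}n\le h^6.$$
By Cauchy–Schwarz, the conditioning changes $\mathbb EF$ by $O(Mh^3)$.

The conditioned law can also be produced by resampling the phases of the pattern. With probability $1-O(h^3)$, its old edges have $h_e\le h^3$. Then they are active neither before nor after resampling, so $B$ is unchanged. Up to $O(h^3)$ on the vertices of the pattern, $H$ changes by
$$V=\sum_i\sigma_it_i\Big(\Pi_{e_i}+\varsigma_i(\omega_{u_iv_i}E_{u_iv_i}+\omega_{v_iu_i}E_{v_iu_i})\Big),\qquad e_i=u_iv_i.$$
Here the $t_i\in[h,2h]$ are identically distributed, the $\varsigma_i$ are fair signs, and all are independent of each other and of everything else. Their laws do not depend on the $\sigma_i$. These facts follow from the symmetries $\theta_e\mapsto-\theta_e$ and $\theta_e\mapsto\theta_e+\pi$.

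Comparing the two descriptions by Taylor's formula, we obtain for every choice of the $\sigma_i$
$$\mathbb E\big(nF'[V]+\tfrac12n^2F''[V,V]\big)=O(Mh^3).\tag{4.3}$$

Let $j_0=\mathbb E\operatorname{avg}_uJ_{uu}$, $j_1=\mathbb E\operatorname{avg}_{u,v}J_{uv}$ and $\delta=M(h+n^{-a})$. Separate (4.3) by parity in the $\sigma_i$.

- For type 1, the odd part gives $\mathbb EF'[\mathrm{Id}]=O(Mh^2)$.
- For type 1, the even part and (4.2) give $2j_0+2j_1+4\mathbb E\mathcal LF=O(\delta)$.
- For type 2, the part odd in both signs gives $4j_1=O(\delta)$.
- For type 3, the part odd in both signs gives $j_0+3j_1=O(\delta)$.

Together these yield $\mathbb E\mathcal LF=O(\delta)$. ∎

**Proposition 7.** *The spectrum of $X/\pi$ converges in law to $\mathrm{Sine}_\beta$. The number of eigenvalues in any fixed bounded interval is uniformly integrable.*

*Proof.* By Proposition 6, $\mathbb E\exp(i\operatorname{Tr}\varphi(X+W_s))$ changes by at most $Tn^{-\kappa+C\varepsilon}=o(1)$ on $0\le s\le T$. So it suffices to treat $X+W_T$. This has the law of $n(H+\sqrt tW)$ with $t=n^{-1+3\varepsilon}$.

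Condition on $H$ and diagonalize it. With probability tending to one, $\|H\|\le n^{10}$. By a net argument, with probability tending to one we also have $|m-m_*|\le n^{-\varepsilon/4}$ throughout the domain of Proposition 4. Bounds on $\operatorname{Im}m$ for $1\le\eta\le10$ follow from those at $\eta=1$. So Theorem A applies with $g=n^{-1+2\varepsilon}$ and $g'=n^{-1/4}$.

Fix $0<\delta<1/2$. For large $n$ and $z$ near $i0$, the map $\mu\mapsto m(z+t\mu)$ sends the disc $|\mu-i|\le\delta$ into itself. Its fixed point $m_t(z)$ therefore lies in that disc, so $\rho_t\to1/\pi$.

Since $\mathrm{Sine}_\beta$ is determined by its correlation functions, convergence in law follows. By (3.2) the mean counts converge to the means of the limit, which gives uniform integrability. ∎

## 5. The velocity matrix is locally the identity

**Proposition 8.** *$\|\langle X\rangle^{-1/2}(B-1)\langle X\rangle^{-1/2}\|\to0$ in probability.*

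*Proof.* **Step 1: one resolvent.** Let $|\zeta|\le n$ and $\operatorname{Im}\zeta\ge n^{2\varepsilon}$. Put
$$Z_e=\operatorname{Tr}(B_e\operatorname{Im}R(\zeta))\ge0,\qquad Z=\sum_{e\ \mathrm{active}}Z_e.$$
We claim that $\mathbb E(Z-1)^2\le C/\rho$.

Between poles, $Z_e/w_e$ is the $\theta_e$-derivative of the periodic function
$$\int n_-(X-x)\operatorname{Im}\frac1{x-\zeta}\,dx.$$
By interlacing, this function drops by at most $\pi$ at each of the two poles. So the average of $Z_e$ over $\theta_e$ is at most $w_e$, and $\mathbb EZ\le1$.

Next average instead over all the other phases, using (3.1). Each eigenvalue $\mu$ in (2.1) sweeps $\mathbb R$ once, and $e$ is active whenever $2/\rho\le|\mu|\le\rho$. Thus
$$\mathbb E[Z_e;\ e\text{ active}]\ge\frac{w_e}\pi\int_{2/\rho\le|\mu|\le\rho}\operatorname{Im}\frac{1}{\mu-\zeta/n-i(d-1)/d}\,d\mu\ge w_e(1-C/\rho).$$
So $\mathbb EZ\ge1-C/\rho$.

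Changing one phase changes $Z$ by at most $\delta=C(\|B\|+\rho^2)/\operatorname{Im}\zeta\prec n^{-2\varepsilon}$. Therefore
$$\mathbb EZ^2\le\sum_e\mathbb E\big[Z_e\inf\nolimits_{\theta_e}Z\big]+\mathbb E[\delta Z]\le1+n^{-\varepsilon}(\mathbb EZ^2)^{1/2}.$$
The claim follows.

Let $f(\zeta)=\operatorname{Tr}R(\zeta)B^\circ$. With Proposition 4, the claim gives $\mathbb E(\operatorname{Im}f(\zeta))^2\le C/\rho$ for $|\zeta|\le2\sqrt n$ and $\operatorname{Im}\zeta\ge n^{2\varepsilon}$. We also have
$$f'(iy)=\frac1\pi\int\frac{\operatorname{Im}f(x+iy/2)}{(x-iy/2)^2}\,dx.$$
The region $|x|>\sqrt n$ contributes at most $Cn^{-1/2}\|B^\circ\|\operatorname{Im}\operatorname{Tr}R(i\sqrt n+iy/2)\prec n^{-1/2}$. Hence
$$\mathbb E\Big[\frac{(\operatorname{Im}f(iy))^2}{y^2}+|f'(iy)|^2\Big]\le\frac C{\rho y^2},\qquad n^{3\varepsilon}\le y\le n^{4\varepsilon}.\tag{5.1}$$

**Step 2: two resolvents.** For resolvents $R_1,R_2$ of $X$, direct differentiation gives
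$$\mathcal L\operatorname{Tr}(R_1B^\circ R_2B^\circ)=(\operatorname{Tr}R_1)\operatorname{Tr}(R_1^2B^\circ R_2B^\circ)+(\operatorname{Tr}R_2)\operatorname{Tr}(R_1B^\circ R_2^2B^\circ)+(\operatorname{Tr}R_1R_2B^\circ)^2+\mathcal E.$$
Here $\mathcal E=0$ for $\beta=2$. For $\beta=1$ it is a sum of three traces, each containing four resolvents and two factors $B^\circ$.

Take $R_1,R_2\in\{R(iy),R(-iy)\}$, with $y$ as in (5.1). We have
$$\operatorname{Tr}R(\pm iy)\mp i\prec n^{-\varepsilon/3},\qquad\partial_yR(\pm iy)=\pm iR(\pm iy)^2,\qquad\operatorname{Tr}RR^*\prec1/y,\qquad\|R\|\le1/y.$$
Expanding $\operatorname{Im}R(iy)=(R(iy)-R(-iy))/2i$ therefore yields
$$\mathcal L\Psi(iy)-\partial_y\Psi(iy)-\frac{(\operatorname{Im}f(iy))^2}{2y^2}+\frac12\operatorname{Re}\big(f'(iy)^2\big)\prec\frac{n^{-\varepsilon/3}}{y^2}.$$
By Proposition 6 and (5.1), $|\partial_y\mathbb E\Psi(iy)|\le C/(\rho y^2)$. Also $\Psi(in^{4\varepsilon})\prec n^{-4\varepsilon}$. Integrating down to $y_0=n^{3\varepsilon}$ gives
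$$\mathbb E\Psi(iy_0)\le C/(\rho y_0).\tag{5.2}$$

**Step 3: microscopic scales.** Let $P_y(\lambda)=y/(\lambda^2+y^2)$. In an eigenbasis of $X$,
$$\Psi(x+iy)=\sum_{j,l}|B^\circ_{jl}|^2P_y(\lambda_j-x)P_y(\lambda_l-x).$$
For $1\le y\le y_0$ we have
$$\sup_{|x|\le y_0}P_y(\lambda-x)\le C\frac{y_0}yP_{y_0}(\lambda),\qquad\operatorname{avg}_{|x|\le y_0}P_y(\lambda-x)\le CP_{y_0}(\lambda).$$
By (5.2), it follows that $\operatorname{avg}_{|x|\le y_0}\mathbb E\Psi(x+iy)\le C/(\rho y)$. Proposition 6 gives $|\partial_x\mathbb E\Psi(x+iy)|\le n^{-\kappa+C\varepsilon}$, so also $\mathbb E\Psi(iy)\le C/(\rho y)$. Thus
$$\mathbb E\sum_{\langle\lambda_j\rangle,\langle\lambda_l\rangle\le y}|B^\circ_{jl}|^2\le Cy/\rho,\qquad1\le y\le y_0.$$
Splitting dyadically according to $\max(\langle\lambda_j\rangle,\langle\lambda_l\rangle)$, we get
$$\mathbb E\sum_{\langle\lambda_j\rangle,\langle\lambda_l\rangle\le y_0}\frac{|B^\circ_{jl}|^2}{\langle\lambda_j\rangle\langle\lambda_l\rangle}\le\frac{C\log n}\rho\to0.$$
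The rest of $\langle X\rangle^{-1/2}B^\circ\langle X\rangle^{-1/2}$ has norm at most $2\|B^\circ\|y_0^{-1/2}\prec n^{-\varepsilon}$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Fix $t>0$, and let $U$ be the number of eigenvalues of $X$ in $(0,t]$. We show that
$$\mathbb E\big|\mathcal N(0,t]-U\big|\to0.\tag{6.1}$$

Obtain $\theta^t$ from $\theta$ by adding $tw_e$ to the active phases only. An active phase is at distance at least $1/(d\rho)$ from a pole, and it moves by $O(1/(nd))$. So no pole is crossed, and the eigenvalues of $H_e'$ change by factors $1+O(\rho/n)$. Hence
$$\|nH(\theta^t)-(X-tB)\|\le C\|B\|\rho/n.$$
By Proposition 8, for each fixed small $\delta>0$, with probability tending to one,
$$X-t-\delta\langle X\rangle\le nH(\theta^t)\le X-t+\delta\langle X\rangle.$$
The two outer matrices have the same $n_-$ as $X-t$, unless $X$ has an eigenvalue within $C_t\delta$ of $t$. By (3.2) that event has probability $O(\delta)$. Letting $\delta\to0$ and using the monotonicity of $N$, we conclude that with probability tending to one
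$$\mathcal N(0,t]\ge N(\theta^t)-N(\theta)=U.$$
Since $U$ is uniformly integrable, $\mathbb E(U-\mathcal N(0,t])_+\to0$. Lemma 3 and (3.2) give $\mathbb E(\mathcal N(0,t]-U)\to0$. Together these prove (6.1).

The same argument, moving the phases backwards, applies to $(-t,0]$. So in any finite family of bounded intervals, the counts $\mathcal N$ agree with the eigenvalue counts of $X$ with probability tending to one. Proposition 7 and Section 2 now give convergence in law to $\mathrm{Sine}_\beta$.

For fixed $n$ the local counts are bounded, and by Lemma 3 their moments are bounded uniformly in $n$. This gives convergence of the correlation functions.

For the spacings, take $g,\chi\in C_c(\mathbb R)$ with $\int\chi=1$. On ordered configurations $(x_j)$ consider the functional $\sum_j\chi(x_j)g(x_{j+1}-x_j)$. It is continuous and is bounded by a constant times a local count, so its expectation converges. By Weyl's law, its average over $k$ is the limiting empirical mean of $g(L(k_{j+1}-k_j)/\pi)$. Its expectation under $\mathrm{Sine}_\beta$ is the integral of $g$ against the Gaudin–Mehta distribution. ∎

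*Proof of Corollary 2.* The trace formula ([KS]; [KPS, Theorem 4.1 and the proof of Proposition 5.1]) states that, for a constant $c$,
$$\sum_j(\delta_{k_j}+\delta_{-k_j})=\frac L\pi+c\,\delta_0+\frac1\pi\sum_\ell\mathcal A(\ell)\cos(k\ell).$$
Let $\hat\varphi(t)=\int\varphi(x)e^{-2\pi itx}dx$ be real, even, smooth and compactly supported. Then, as $k\to\infty$,
$$\sum_j\varphi\big(\tfrac L\pi(k_j-k)\big)=\hat\varphi(0)+\frac1L\sum_\ell\mathcal A(\ell)\,\hat\varphi(\ell/2L)\cos(k\ell)+o(1).$$
The sum on the right is finite. Its variance over $k$ is $2\sum_\ell(\mathcal A(\ell)/2L)^2\hat\varphi(\ell/2L)^2$.

By Theorem 1, this variance converges to the corresponding variance for $\mathrm{Sine}_\beta$, which is $2\int_0^\infty\hat\varphi^2K_\beta$. The tails of $\varphi$ are controlled by Lemma 3 and stationarity. Finally, any nonnegative function in $C_c(0,\infty)$ is a uniform limit of functions $\hat\varphi^2$ with a common compact support. ∎
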